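\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Genealogies in pushed waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Etheridge and Penington introduced a spatial Moran model in which a favoured allele spreads as a travelling wave. The wave is pushed when a selection parameter $\alpha$ lies in $(0,2)$, and they showed that for $\alpha<1$ the genealogy of a sample from the front converges to Kingman's coalescent. We find the limiting genealogy for every $\alpha\in(0,2)$. For $\alpha<3/2$ it is Kingman's coalescent, as they conjectured. At $\alpha=3/2$ it is again Kingman's coalescent, on a timescale that is shorter by a logarithm. For $3/2<\alpha<2$ it is an explicit coalescent with multiple mergers. This coalescent has the predicted timescale and the predicted power law for small mergers, but it is not the predicted Beta coalescent.
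\end{abstract}

\section{Introduction and main results}

We study the ancestry of a favoured allele $A$ as it invades a one-dimensional habitat occupied by an allele $a$. When selection acts on diploid individuals and the population is infinitely dense, the frequency of $A$ solves, in suitable units,
\begin{equation}\label{pde}
\partial_tu=\partial_{xx}u+f(u),\qquad f(u)=u\gamma(u),\qquad \gamma(u)=(1-u)(2u-1+\alpha).
\end{equation}
For $\alpha\in(0,2)$ the invasion is described by the wave $g(x-\alpha t)$, where $g(x)=(1+e^x)^{-1}$. This wave is \emph{pushed}: it is faster than the linearisation at $u=0$ would suggest. In a large but finite population, the genealogy of the alleles at the front is determined by the small random fluctuations around this wave.

\subsection*{Fully pushed and semi-pushed waves}

Birzu, Hallatschek and Korolev~\cite{BHK18} used simulations and formal calculations to divide pushed waves into two classes. In the \emph{fully pushed} class, $\alpha<3/2$, they predicted Kingman's coalescent, on a timescale proportional to the population density. In the \emph{semi-pushed} class, $3/2<\alpha<2$, they predicted multiple mergers, on a timescale given by the density to the power $\beta-1$, where $\beta=1/(\alpha-1)$. In~\cite{BHK21} they compared the front to a well-mixed population with a heavy-tailed offspring distribution. This leads, as in~\cite{Sch03}, to the Beta$(2-\beta,\beta)$ coalescent.

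Etheridge and Penington~\cite{EP} proved convergence to Kingman's coalescent in an individual-based model when $\alpha<1$, and conjectured it for all $\alpha<3/2$. Their proof uses the negativity of the growth rate $\gamma(0)=\alpha-1$ ahead of the front. More recently, Etheridge, Forien, Hughes and Penington~\cite{EFHP} showed that for $\alpha<3/2$ the \emph{position} of the front in the corresponding stochastic PDE converges to a Brownian motion with drift. They do not obtain genealogies, and they leave $\alpha\ge3/2$ open.

More is known when the interaction is replaced by a fixed environment. Tourniaire~\cite{T} introduced a branching Brownian motion with absorption that imitates a pushed front, building on the analysis of pulled fronts in~\cite{BBS}. Its genealogy is that of a finite variance branching process in the fully pushed case~\cite{ST}, and that of a stable branching process in the semi-pushed case~\cite{FST}. In these models a large family does not alter its environment. We shall see that in the interacting model it does, and that this changes the limit.

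\subsection{Definition of the model}

We use the model of~\cite{EP}. Fix $m,s_0>0$ and $\alpha\in(0,2)$. Each site $x\in\frac1n\Z$ carries $N=N(n)$ individuals $(x,1),\dots,(x,N)$, each of type $A$ or $a$. Put $r_n=n^2/(2N)$ and $s_n=2s_0/n^2$. According to independent Poisson processes, $(x,i)$ is replaced by an offspring of
\begin{enumerate}\itemsep0pt
\item $(x,j)$, at rate $r_n(1-(\alpha+1)s_n)$ for each $j\ne i$;
\item $(x,j)$, at rate $r_n\alpha s_n$ for each $j\ne i$, provided that $(x,j)$ has type $A$;
\item $(x,j)$, at rate $r_ns_n/N$ for each ordered pair $(j,k)$ with $i,j,k$ distinct, provided that $(x,j)$ and $(x,k)$ have the same type;
\item $(y,j)$, at rate $mr_n$ for each $j$ and each $y=x\pm\frac1n$.
\end{enumerate}
Offspring inherit the type of their parent. Let $p^n_t(x)$ be the proportion of type $A$ at $x$, and let $\mu^n_t=\sup\{x:p^n_t(x)\ge1/2\}$. Given $p^n_0$, the initial types are arranged uniformly at random within each site.

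\subsection{Main results}

Write $\mathrm B$ for the Beta function, and set
\[
\kappa=\sqrt{\frac{2s_0}m},\qquad \ep=\frac{(2m+1)\kappa}{s_0}\,\frac nN,\qquad L=\log\frac1\ep,\qquad Z_0=\mathrm B(\alpha,2-\alpha).
\]
For $\alpha\in[3/2,2)$, let
\begin{equation}\label{theta}
\beta=\frac1{\alpha-1},\qquad \theta=\frac{\alpha(\alpha+1)}{6(\alpha-1)},\qquad J(w)=1-(1+w)^{-\theta}.
\end{equation}
Let $\mathcal V$ be the increasing bounded solution of
\begin{equation}\label{kpp}
\mathcal V''-\alpha\mathcal V'+(\alpha-1)\mathcal V=\tfrac12\mathcal V^2,\qquad \mathcal V(x)\sim e^{(\alpha-1)x}\ \text{ as }x\to-\infty.
\end{equation}
This is the reflection of a classical Fisher--KPP wave of non-minimal speed. The integral $I=\int_\R e^{-x}\mathcal V(x)^2dx$ is finite when $\alpha>3/2$. The coalescence timescale $\tau=\tau_n$ is defined by
\begin{equation}\label{tau}
\frac1\tau=\begin{cases}
\mathrm B(2\alpha,3-2\alpha)\,Z_0^{-2}\,\ep,& 0<\alpha<3/2,\\[2pt]
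2Z_0^{-2}\,\ep L=8\pi^{-2}\ep L,&\alpha=3/2,\\[2pt]
\dfrac{I}{2\Gamma(-\beta)(\theta Z_0)^\beta}\,\ep^{\beta-1},&3/2<\alpha<2.
\end{cases}
\end{equation}
For $\alpha\le3/2$, let $\Pi$ be Kingman's coalescent. For $\alpha>3/2$, let $\Pi$ be the $\Lambda$-coalescent~\cite{Pit,Sag} in which any $k\ge2$ given blocks out of $b$ merge at rate
\begin{equation}\label{rates}
\int_0^\infty J(w)^k(1-J(w))^{b-k}\,w^{-1-\beta}\,dw .
\end{equation}
We assume that $p^n_0(x)=1$ for $x\le-N$, and that
\begin{equation}\label{A}
\begin{cases}
p^n_0(x)=0\text{ for }x\ge N\ \text{ and }\ \sup_x|p^n_0(x)-g(\kappa x)|\le b_1,&\text{if }\alpha<1,\\
p^n_0(x)=0\text{ for }x\ge(\log N)^2\ \text{ and }\ p^n_0(x)\ge1/3\text{ for }x\le0,&\text{if }\alpha\ge1.
\end{cases}\tag{A}
\end{equation}

\begin{theorem}\label{main}
Let $\alpha\in(0,2)$. Suppose that $N\ge n^{a_1}$ for some $a_1>1$, and that $\log n/\log\log N\to\infty$. There is $b_1>0$ such that, under~\eqref{A}, the following holds. Let $T_n/\tau\to\infty$ with $\log T_n=O(\log N)$, and fix $k_0$ and $K_0$. At time $T_n$ choose $k_0$ distinct type $A$ individuals within distance $K_0$ of $\mu^n_{T_n}$, by any rule that depends only on the configuration of types at that time. Let $\mathcal T^n_{i,j}$ be the time back to the most recent common ancestor of the $i$th and $j$th of them. Then, as $n\to\infty$,
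\[
\big(s_0\,\mathcal T^n_{i,j}/\tau\big)_{i,j\le k_0}\ \stackrel d\longrightarrow\ (\mathcal T_{i,j})_{i,j\le k_0},
\]
where $\mathcal T_{i,j}$ is the time at which $i$ and $j$ coalesce in $\Pi$.
\end{theorem}

For $\alpha<1$ this contains Theorem~1.2 of~\cite{EP}, which requires $N\ge n^{a_2}$ with $a_2>3$, $\log n\ge(\log N)^{a_0}$, and a continuity condition on $p_0^n$. For $1\le\alpha<3/2$ it proves their conjecture. We do not treat $\alpha\ge2$, where the wave is no longer pushed.

\begin{cor}
For $3/2<\alpha<2$ the limiting genealogy is not a Beta coalescent, for any choice of parameters and any linear change of time.
\end{cor}
\begin{proof}
Substituting $y=J(w)$ in~\eqref{rates} gives
\[
\Lambda(dy)=\theta^{-1}y^2\big(1-(1-y)^{1/\theta}\big)^{-1-\beta}(1-y)^{\beta/\theta-1}\,dy .
\]
The merger rates determine $\Lambda$. Considering the behaviour at $0$ and at $1$, we see that $\Lambda$ is a multiple of a Beta distribution only if $1-(1-y)^{1/\theta}$ is proportional to $y$, that is, only if $\theta=1$. But $\theta-1=(2-\alpha)(3-\alpha)/(6(\alpha-1))>0$.
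\end{proof}

Setting $\theta=1$ would give the Beta$(2-\beta,\beta)$ coalescent. Since $1<\theta<5/4$, the discrepancy is numerically small.

\subsection{Strategy of the proof}

We work forwards in time with tracers, that is, neutral colours passed from parent to offspring~\cite{HN,DF,EP}. We show that the colour frequencies at the front converge to the Fleming--Viot process dual to $\Pi$. For finitely many sites, a Wright--Fisher limit of this kind is proved in~\cite{FSTT}.

In the frame of the wave, the long-term contribution of an individual at $x$ to the front is proportional to its reproductive value $\psi(x)=e^{\alpha x}g(x)$; see~\cite{GGHR}. Reproduction perturbs the total reproductive value with variance of order $\ep\int g\psi^2$ per unit time, and this is finite exactly when $\alpha<3/2$. For larger $\alpha$, rare families founded near $x=\beta L$ acquire a reproductive value $W$ of order one. We find the law of $W$ from an exponential martingale built from~\eqref{kpp}.

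The form of $J$ has the following heuristic explanation. Such a family is absorbed by the front slowly, over a time of order $\sqrt L$. Let $Z_1=\int g'(x)^2e^{\alpha x}dx$. If the front has already advanced by $\nu$, then absorbing an amount $dW$ advances it by $e^{-(\alpha-1)\nu}dW/Z_1$, and replaces a fraction $e^{-(\alpha-1)\nu}dW/Z_0$ of its members. So the total advance satisfies $e^{(\alpha-1)\nu}=1+W/(\beta Z_1)$, and the fraction not replaced is $e^{-\nu Z_1/Z_0}$. Since $Z_1/Z_0=\alpha(\alpha+1)/6$, this fraction equals $1-J(W/(\theta Z_0))$.

We never estimate the drift of the colour frequencies. Instead we use neutrality to show that they are close to an exact martingale, so that only second order terms are needed.

In Section~\ref{s2} we reduce Theorem~\ref{main} to three propositions. Two of them are proved in Sections~\ref{s3} and~\ref{s4}, and the third in Sections~\ref{s5}--\ref{s7}.

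\section{Proof of Theorem~\ref{main}}\label{s2}

From now on we multiply space by $\kappa$ and time by $s_0$, drop the index $n$, and work in the frame moving at speed $\alpha$. Thus $p_t$ is a function on $h\Z-\alpha t$, where $h=\kappa/n$. Equations involving the lattice Laplacian $\Delta_h$ are written in the resting frame, and $P_s=e^{s\Delta_h}$. We put $\ip uv=h\sum_xu(x)v(x)$ and $g_\mu=g(\cdot-\mu)$, and we write $(\cF_t)$ for the filtration of the particle system.

Our assumptions give $L\asymp\log N$. We call a deterministic sequence \emph{negligible} if it is $o(L^{-k})$ for every $k$. Both $h$ and all positive powers of $\ep$ are negligible. The symbol $\nn$ denotes a negligible sequence, which may change from line to line.

Fix $\eta>0$, sufficiently small in terms of $\alpha$, and let $\lambda=(\alpha-1)^++\eta$. Define
\[
|v|_\lambda=\ip{|v|}{e^{\lambda x}},\qquad |v|_\psi=\ip{|v|}\psi,\qquad \|v\|=\|v\|_\infty+|v|_\lambda .
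\]
A superscript $\mu$ on a norm means that its weight is translated by $\mu$. The constants $c_0,c_1,c_2$ below depend only on $\alpha$, while $c$ and $C$ may depend on $\eta$.

Suppose that the type $A$ individuals carry heritable colours $k$ from a finite set. Let $q_t^k(x)$ be the proportion of individuals at $x$ with colour $k$, so that $\sum_kq^k_t=p_t$. Write $q_t=(q^k_t)_k$ and $Y_t=q_t(\mu_t)/p_t(\mu_t)$. For a polynomial $F$, set $\cR_F(y,y')=F(y')-F(y)-\nabla F(y)\cdot(y'-y)$, and
\[
GF(y)=\begin{cases}\frac12\sum_{k,l}y_k(\delta_{kl}-y_l)\partial_k\partial_lF(y),&\alpha\le3/2,\\[3pt]
\int_0^\infty\sum_ky_k\,\cR_F\big(y,y+J(w)(e_k-y)\big)w^{-1-\beta}dw,&\alpha>3/2.\end{cases}
\]
The operator $G$ does not increase the degree of a polynomial, and it is dual to $\Pi$~\cite{BLG}. That is, if $F(y)=\prod_iy_{k_i}$, then $e^{tG}F(y)$ is the probability that each $i$ receives colour $k_i$ when the blocks of $\Pi_t$ are coloured independently with law $y$.

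We divide time into \emph{steps} of a fixed length $t_0$, chosen in Lemma~\ref{stab}, in such a way that $T_n$ is a step time. For the step starting at $t$, let $(u_s)_{s\le t_0}$ solve $\partial_su=\Delta_hu+f(u)$ with $u_0=p_t$. Let $\cK_{t,s}$ be the solution operator of $\partial_sz=\Delta_hz+\gamma(u_s)z$, so that $\cK_{t,s}p_t=u_s$. The noise in the step is
\[
\zeta^k_{t,s}=q^k_{t+s}-\cK_{t,s}q^k_t,\qquad \zeta_{t,s}=\sum_k\zeta^k_{t,s}=p_{t+s}-u_s .
\]
We omit $s$ when $s=t_0$. The step is \emph{calm} if $|\zeta_t|_\lambda^{\mu_t}\le\ep^\eta$.

Let $\ell_1\sim L^3$ and $\ell\sim L^{10}$ be multiples of $t_0$. A step time $t$ is \emph{regular} if all steps in $[t-2\ell_1,t]$ are calm and $\|p_s-g_{\mu_s}\|^{\mu_s}\le(h+\ep^\eta)^{1/2}$ at all step times $s$ in this interval.

\begin{prop}\label{reg}
A step time $t\ge L^5$ with $\log t=O(L)$ is regular with probability $1-o(1)$, uniformly in $t$.
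\end{prop}

A \emph{block} starts at a regular time, which we take to be $0$ when describing it. Let $\sigma$ be the end of the first step after $0$ that is not calm. If $\sigma>\ell$, the block ends at $\ell^+=\ell$. Otherwise we say that there is a \emph{storm}, and the block ends at $\ell^+=2\ell$. For a constant $R$, let
\[
D=\max\big\{|q_s(x)/p_s(x)-Y_0|:\ s\in[0,\ell_1]\text{ a step time},\ |x-\mu_s|\le R\big\}.
\]
We say that the front is \emph{steady} on a time interval if, on that interval,
\begin{equation}\label{steady}
\|p_s-g_{\mu_s}\|_\infty=o(1),\quad |\mu_s-\mu_{s'}|=o(1)\text{ for }|s-s'|\le t_0,\quad |p_s|_\lambda^{\mu_s}\le e^{2L^2}\text{ at step times}.
\end{equation}
Here $o(1)$ is a deterministic sequence, supplied by the next proposition.

\begin{prop}\label{block}
Fix $K\ge1$, $R$ and $F$. There is an event $\cS$ (success), determined by $(p_s)_{s\le\ell^+}$, on which the front is steady throughout the block and $\ell^+$ is regular. Suppose that the colours were assigned by time $-\ell_1$. Then, uniformly over $E\in\cF_0$ on which $0$ is regular,
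\begin{enumerate}\itemsep0pt
\item[(i)] $\Pp(E,\sigma\le\ell)=o(1)$ and $\Pp(E\setminus\cS)\le(C/K+o(1))\,\ell/\tau$;
\item[(ii)] $\E[\cR_F(Y_0,Y_{\ell^+});E\cap\cS]=\big(\E[GF(Y_0);E]+O(1/K)+o(1)\big)\,\ell/\tau$;
\item[(iii)] $\E[D^2;E\cap\cS]=o(\ell/\tau)$.
\end{enumerate}
The constants in $C/K$ and $O(1/K)$ do not depend on $K$.
\end{prop}

We say that a lineage \emph{visits the front} at a step time $s$ if it is then within distance $R$ of $\mu_s$.

\begin{prop}\label{rec}
If $R$ is large, then for each step time $s$ the following event has probability at most $e^{-L^2}$ for large $n$: the front is steady on $[s,s+\ell_1]$, and some type $A$ lineage visits the front at time $s+\ell_1$ but at no step time in $[s,s+\ell_1)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $R\ge\kappa K_0$ as in Proposition~\ref{rec}. Let $s<s'$ belong to the grid $T_n-\ell\Z$, with $T_n-C\tau\le s<s'\le T_n$, and suppose that the colours were assigned by time $s-\ell$. We claim that
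\begin{equation}\label{moment}
\E F(Y_{s'})-\E F(Y_s)=\frac\ell\tau\sum_{t\in[s,s')\text{ in the grid}}\E\,GF(Y_t)+o(1).
\end{equation}
Run consecutive blocks, starting at times $s=\mathsf t_0<\mathsf t_1<\cdots$. Let $j_*$ be the first $j$ such that $\mathsf t_j=s'$, or the block starting at $\mathsf t_j$ is unsuccessful or ends after $s'$. If $s$ is not regular, let $j_*=0$. By Propositions~\ref{reg} and~\ref{block}(i), each grid time in $[s,s']$ is one of $\mathsf t_0,\dots,\mathsf t_{j_*}$ with probability at least $1-C/K-o(1)$. Put
\[
\bar Y_j=Y_{\mathsf t_{j\wedge j_*}},\qquad \hat Y_j=\E[\bar Y_\infty\mid\cF_{\mathsf t_{j\wedge(j_*+1)}}].
\]
Then $\hat Y$ is a bounded martingale, and $\hat Y_j=\bar Y_j$ for $j>j_*$.

Choose a type $A$ individual uniformly from the site $\mu_{\mathsf t_{j_*}}$ at time $\mathsf t_{j_*}$, so that its colour has conditional law $\bar Y_\infty$. Let $\mathcal B$ be the union of the events in Proposition~\ref{rec} over the step times in $[s,s']$. Outside $\mathcal B$, successive visits of its lineage to the front are at most $\ell_1$ apart. So if $j<j_*$, there is a latest visit $\varrho$ in $(\mathsf t_j,\mathsf t_j+\ell_1]$.

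The event $\{j<j_*,\ \varrho=t\}$ is determined by $p$ and by the positions of the lineage from time $t$ onwards. The dynamics after time $t$ are invariant under permutations of the type $A$ individuals at a site. Hence, given $\cF_t$, this event, and the position $x$ of the lineage at time $t$, the colour of the lineage has law $q_t(x)/p_t(x)$. Writing $D_j$ for the variable $D$ of block $j$, we obtain
\[
|\hat Y_j-\bar Y_j|\le C\,\E[D_j\one_{j<j_*}+\one_{\mathcal B}\mid\cF_{\mathsf t_j}]\quad\text{on }\{j\le j_*\}.
\]
By Proposition~\ref{block}(iii), summed over $O(\tau/\ell)$ grid times, $\sum_j\E|\hat Y_j-\bar Y_j|^2=o(1)$.

Since $\hat Y$ is a bounded martingale,
\[
\E F(\hat Y_\infty)-\E F(\hat Y_0)=\sum_j\E\,\cR_F(\hat Y_j,\hat Y_{j+1}),\qquad \sum_j\E|\hat Y_{j+1}-\hat Y_j|^2\le C.
\]
On bounded sets,
\begin{equation}\label{lip}
|\cR_F(x,y)-\cR_F(x',y')|\le C(|x-x'|+|y-y'|)(|y-x|+|y'-x'|).
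\end{equation}
By the Cauchy--Schwarz inequality, we may therefore replace $\hat Y$ by $\bar Y$ at a cost $o(1)$. Proposition~\ref{block}(ii) now gives~\eqref{moment} with an extra error $O(1/K)$. Since $K$ is arbitrary, the claim follows. For polynomials of bounded degree, \eqref{moment} is a closed linear system. Hence $\E F(Y_{s'})=\E[e^{(s'-s)G/\tau}F(Y_s)]+o(1)$.

Now fix $t_1>\dots>t_r>0$ and an integer $Q$. At grid times $T_n-t_i\tau+O(\ell)$, give every type $A$ individual a new, independent, heritable mark, uniform on $\{1,\dots,Q\}$. The colour of an individual is its list of marks. Suppose that a marking at time $t$ splits colour $k$ into the colours $(k,l)$. By the law of large numbers, Proposition~\ref{reg} and Lemma~\ref{mix}, $|q^{(k,l)}_t-Y^k_tp_t/Q|^{\mu_t}_\psi\to0$ in probability. By~\eqref{recolour} below, $Y^{(k,l)}_{t+\ell}-Y^k_t/Q\to0$ in probability.

By Proposition~\ref{block}(iii) and exchangeability within sites, the colours of the sample are asymptotically independent with law $Y_{T_n}$. By duality, their joint law converges to the one obtained by marking the blocks of $\Pi_{t_1},\dots,\Pi_{t_r}$ independently. Two distinct ancestors receive the same mark with probability $1/Q$. Letting $Q\to\infty$, we see that the ancestral partitions of the sample at the $r$ marking times converge jointly to $(\Pi_{t_i})_{i\le r}$. Ancestral partitions only become coarser, and $\Pi$ has no fixed jump times, so the coalescence times converge jointly.
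\end{proof}

\section{Stability of the front and bounds on the noise}\label{s3}

For a smooth test function $\varphi$ we have
\begin{equation}\label{mp}
d\ip{q^k_t}\varphi=\ip{q^k_t}{\Delta_h\varphi-\alpha\varphi'+\gamma(p_t)\varphi}dt+dM^k_t(\varphi),
\end{equation}
where $M^k(\varphi)$ is a martingale. This is \cite[Lemma~3.12]{EP}, whose proof does not use $\alpha<1$.

Treat type $a$ as a colour $0$, with $q^0=1-p$ and $\varphi_0=0$, and let
\[
\hat q(x)=\frac{m^{-1}q(x)+q(x-h)+q(x+h)}{2+m^{-1}}.
\]
For $k\ne l$, colour $k$ replaces colour $l$ at $x$ at rate $(1+O(h^2))(2+m^{-1})Nh^{-2}\hat q^k(x)q^l(x)$. Since $\ep=2(2+m^{-1})/(hN)$, the predictable quadratic variation of $\sum_kM^k(\varphi_k)$ grows at rate
\begin{equation}\label{qv}
(1+O(h^2))\,\frac\ep2\sum_{k,l\ge0}\ip{\hat q^kq^l}{(\varphi_k-\varphi_l)^2}.
\end{equation}
Its jumps are at most $C\ep h^2\max_k\|\varphi_k\|_\infty$.

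The kernel of $P_s$ is at most $Cs^{-1/2}e^{-3|x-y|}$ for $s\le t_0$. With $\phi=-e^{\alpha x}g'$, we have
\begin{equation}\label{adj}
\psi''-\alpha\psi'+\gamma(g)\psi=0,\qquad \phi''-\alpha\phi'+f'(g)\phi=0,
\end{equation}
and $\int g\psi=Z_0$, $\int|g'|\phi=Z_1=\mathrm B(\alpha+2,2-\alpha)$. Suppose that $\cK$ is the solution operator over one step of $\partial_sz=\Delta_hz+Vz$, with $\|V-\gamma(g)\|_\infty\le\omega\le1$. Then~\eqref{adj} and the kernel bound give
\begin{equation}\label{cons}
|\cK^*\psi-\psi|\le C(\omega+h)\psi,\qquad \sup_{|x|\le R}|\cK z(x)|\le C_R|z|_\psi .
\end{equation}
The first bound also holds over part of a step.

The next lemma is a lattice version of the classical stability of pushed fronts in weighted norms~\cite{Sat}.

\begin{lemma}\label{stab}
There are $t_0$, $\delta_0>0$ and $C$ such that the following hold for large $n$.
\begin{enumerate}\itemsep0pt
\item[(a)] Suppose that $\partial_su=\Delta_hu+f(u)$ and $d=\|u_0-g\|\le\delta_0$. Then $\|u_s-g\|\le C(d+h)$ for $s\le t_0$, and $\|u_{t_0}-g_\mu\|^\mu\le d/2+Ch$ for some $|\mu|\le Cd$. The same holds for~\eqref{pde}, with $h=0$.
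\item[(b)] If $\cK$ is as above and $\omega\le\delta_0$, then $|\cK z-Z_0^{-1}\ip z\psi g|_\lambda\le\frac14|z|_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\R$, let $\mathcal A=\partial_{xx}+\alpha\partial_x+\gamma(g)$ and $\mathcal L=\partial_{xx}+\alpha\partial_x+f'(g)$. By~\eqref{adj}, the operators $\psi^{-1}\mathcal A^*\psi$ and $\phi^{-1}\mathcal L^*\phi$ generate diffusions with bounded drift. Their stationary densities are $g\psi/Z_0$ and $|g'|\phi/Z_1$.

Since $(\alpha-1)^+<\lambda<\min(1,\alpha)$, both $\lambda^2-\alpha\lambda+\gamma(g)$ and $\lambda^2-\alpha\lambda+f'(g)$ are at most $-c$ outside a compact set. So $e^{\lambda x}/\psi$ and $e^{\lambda x}/\phi$ are geometric Lyapunov functions for the two diffusions. Harris' ergodic theorem~\cite{HM} gives
\[
|e^{t\mathcal A}z-Z_0^{-1}\ip z\psi g|_\lambda+|e^{t\mathcal L}z+Z_1^{-1}\ip z\phi g'|_\lambda\le Ce^{-ct}|z|_\lambda .
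\]
The second difference also has supremum norm at most $Ce^{-ct}\|z\|$. On a right half-line this follows by smoothing. On the remaining left half-line we may assume $f'(g)\le-1$, and it follows from the maximum principle.

Choose $t_0$ so that these bounds are at most $1/8$ times the norm of $z$. By the local central limit theorem and Duhamel's formula, passing to the lattice and changing the potential by at most $\delta_0$ changes the kernels at time $t_0$ by $o(1)e^{-2|x-y|}$ as $h,\delta_0\to0$. This proves (b).

For (a), $v=u-g$ solves a linear equation with potential $(f(u)-f(g))/(u-g)$ and a forcing term of norm $O(h^2)$. Gronwall's inequality gives the first bound. The potential is then within $C(d+h)$ of $f'(g)$, and the second bound follows with $\mu=\ip{v_0}\phi/Z_1$.
\end{proof}

\begin{lemma}\label{noise}
Let $\tilde p_t(x)=\ip{p_t}{e^{-3|x-\cdot|}}$.
\begin{enumerate}\itemsep0pt
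\item[(a)] For $0<s\le t_0$, we have $\E[\zeta^k_{t,s}(x)^2|\cF_t]\le C\ep s^{-1/2}\tilde p_t(x)$ and $\E[|\zeta^k_{t,s}(x)|\,|\cF_t]\le Cs^{-1/2}\tilde p_t(x)$.
\item[(b)] Fix $C'$. With probability $1-e^{-cL^2}$, in all steps before time $N^{C'}$ we have $\|\zeta_{t,s}\|_\infty\le CL\sqrt\ep$, and $|\zeta^k_{t,s}(x)|\le CL\sqrt\ep$ for $|x|\le N^{2C'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t=0$, and write $\zeta^k_s=\zeta^k_{0,s}$. We have $\E p_s\le CP_sp_0$, and $|\zeta^k_s|\le p_s+u_s$, which gives the second bound in (a). By~\eqref{mp},
\begin{equation}\label{mild}
\zeta^k_s=\int_0^sP_{s-v}\big[\gamma(p_v)\zeta^k_v+(\gamma(p_v)-\gamma(u_v))\cK_{0,v}q^k_0\big]dv+\Xi^k_s,
\end{equation}
where $\Xi^k_s(x)$ is $M^k$ applied to the heat kernel. By~\eqref{qv},
\[
\E\,\Xi^k_s(x)^2\le C\ep\int_0^s(s-v)^{-1/2}P_{s-v}\E\hat p_v(x)\,dv\le C\ep P_s\hat p_0(x).
\]
Summing~\eqref{mild} over $k$ and using Gronwall's inequality gives $\E(p_s-u_s)^2\le C\ep$. Since $\cK_{0,v}q_0^k$ is deterministic and at most $\min(1,CP_vp_0)$, a second application gives $\E(\zeta^k_s)^2\le C\ep P_s\hat p_0$. This proves (a).

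The martingale defining $\Xi^k_s(x)$ has jumps at most $1/N\le C\ep$ and quadratic variation at most $C\ep$. By Freedman's inequality, $\Pp(|\Xi^k_s(x)|>L\sqrt\ep)\le2e^{-cL^2}$. Take a union bound over $|x|\le N^{C}$ and over a time grid of mesh $N^{-C}$, for $C$ large. Between grid times the drift is $O(h^{-2})$, and with probability $1-e^{-cL^2}$ no site in this range jumps more than $L^2$ times.

Types spread by nearest-neighbour events, at rate $O(Nh^{-2})$. So with the same probability $p=1$ to the left of this range and $p=0$ to its right, and the maximum principle extends the bound on $\sum_k\Xi^k$ to all $x$. Now (b) follows from~\eqref{mild} and Gronwall's inequality.
\end{proof}

We take $C'$ large, and from now on we stop the process if (b) fails. This affects none of our estimates, since the weighted sums that we integrate over a block have second moments $N^{O(1)}$. For the same reason we ignore the sites with $|x|>N^{2C'}$ in weighted norms of tracers.

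Let $A_t=\ip{p_t}{e^{\alpha x/2}}$ and $c_0=(2-\alpha)^2/8$. By~\eqref{mp}, there is $\delta_1>0$ such that, as long as $p_t\le\delta_1$ on $[R,\infty)$,
\begin{equation}\label{Adrift}
dA_t\le(C_R-c_0A_t)\,dt+d(\text{martingale}).
\end{equation}
Let $\mathsf s=\max(\frac12,2(\lambda+\eta)/\alpha)<1$. We have $\min(\sqrt{\ep v},v)\le\ep^{1-\mathsf s}v^{\mathsf s}$ for $v\ge0$, and $\tilde p_t\le C\min(1,A_te^{-\alpha x/2})$. So Lemma~\ref{noise}(a) gives
\begin{equation}\label{Anoise}
\E[\,|\zeta^k_t|_\lambda\mid\cF_t]\le C\ep^{1-\mathsf s}(1+A_t)^{\mathsf s}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{rec}]
Colour all type $A$ individuals at time $s$. At each step time, remove the colour from those within distance $R$ of the front, and let $z_t$ be the density of the coloured individuals that remain.

Suppose that $\mu_t=0$. While the front is steady, \eqref{mp} bounds the mean coloured density at the end of the step by $(1+o(1))\cK z_t$, where $\cK$ has potential $\gamma(g)$. By Lemma~\ref{stab}(b), $|\cK z_t|_\lambda\le\frac14|z_t|_\lambda+C|z_t|_\psi$. As $\psi e^{-\lambda x}\to0$ at $\pm\infty$, this is at most $\frac13|z_t|_\lambda$ if $R$ is large. Hence the mean of the recentred weighted norm, restricted to the event that the front has been steady, is halved in each step.

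This mean starts below $e^{2L^2}$, and there are $\ell_1/t_0\asymp L^3$ steps. A single coloured individual at the front has weight at least $N^{-3}$. Markov's inequality completes the proof.
\end{proof}

\section{Regular times occur with high probability}\label{s4}

\begin{proof}[Proof of Proposition~\ref{reg}]
Fix $\delta>0$, small in terms of $\alpha$, $\delta_0$ and $\delta_1$. By Lemma~\ref{noise}(b) and the local central limit theorem, over any bounded time interval $p$ is uniformly approximated by the solution of~\eqref{pde} with the same initial data.

\emph{Step 1.} We show that for each $\delta'>0$ there is $K'$ with the following property. For $t\ge L^4$ with $\log t=O(L)$ and large $n$, with probability at least $1-\delta'$ there is $z$ such that
\begin{equation}\label{tight}
p_t\ge1-\delta\ \text{ on }(-\infty,z]\qquad\text{and}\qquad\ip{p_t}{e^{\alpha(x-z)/2}}\le K'.
\end{equation}

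Suppose first that $\alpha<1$. We use the following consequence of~\cite{FM}, from \cite[Lemma~3.4 and Proposition~3.5]{EP}. If $\|u_0-g\|_\infty$ is small enough, then the solution of~\eqref{pde} satisfies $\|u_t-g\|_\infty\le C\|u_0-g\|_\infty$, and $\|u_t-g_\mu\|_\infty\le Ce^{-ct}$ for some $|\mu|\le1$. Iterating this over intervals of a fixed large length shows that, after a bounded time, $\|p_t-g_{\mu_t}\|_\infty$ and $\sup_{s\le1}|\mu_{t+s}-\mu_t|$ stay below any given constant.

Apply~\eqref{mp} to $\min(e^{\alpha x/2},N^4)$, recentred at the front at integer times. Since $\gamma(0)<0$, we obtain an inequality of the form~\eqref{Adrift}. The initial mean is $N^{O(1)}$, so the mean is bounded after time $L^2$. With high probability no individual then lies where the minimum equals $N^4$, and~\eqref{tight} follows.

Now let $\alpha\ge1$. By Aronson and Weinberger~\cite{AW}, in the resting frame every nonzero solution of~\eqref{pde} with values in $[0,1]$ tends to $1$ uniformly on $\{|x|\le ct\}$, for each $c<\alpha$. For $s\ge2t_0$, the function $p_s$ is within $o(1)$ of a function with bounded Lipschitz constant. Iterating over bounded time intervals, we find $t_1$ such that
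\begin{equation}\label{spread}
p_s(y)\ge\delta\quad\Longrightarrow\quad p_{s+v}\ge1-\delta\ \text{ on }[y-\alpha v,\,y-\delta v]\quad\text{for all }v\ge t_1 .
\end{equation}
In the same way, \eqref{A} gives $p_t\ge1-\delta$ on $(-\infty,-\delta t]$ for $t\ge t_1$. Let
\[
\mathcal D_t=\sup\{y-\delta(t-s):2t_0\le s\le t,\ p_s(y)\ge\delta\}.
\]
Then $\mathcal D_t+\delta t$ is nondecreasing, and $p_t<\delta$ to the right of $\mathcal D_t$. So~\eqref{Adrift} holds for $\ip{p_t}{e^{\alpha(x-\mathcal D_t)/2}}$, with $c_0/2$ in place of $c_0$. Its initial mean is at most $e^{CL^2}$, so its mean is bounded for $t\ge L^3$. By Doob's inequality and the Lipschitz property,
\[
\Pp(\mathcal D_{s+1}-\mathcal D_s>v)\le Ce^{-\alpha v/2}\quad\text{for }s\ge L^3,\qquad \Pp(\mathcal D_{L^3+1}>CL^3)=o(1).
\]
By~\eqref{spread}, $p_t\ge1-\delta$ on $[\mathcal D_{t-j}-\alpha j,\mathcal D_{t-j}-\delta j]$ for each integer $j\in[t_1,t-L^3]$. Outside an event of probability $Ce^{-cj_0}+o(1)$, those intervals with $j\ge j_0$ overlap consecutively, and the last one meets $(-\infty,-\delta t]$. For $j_0$ large, we obtain~\eqref{tight} with $z=\mathcal D_{t-j_0}-\delta j_0$.

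\emph{Step 2.} Let $\delta''>0$. We show that there is $t_2$ such that every solution of~\eqref{pde} whose initial data satisfy~\eqref{tight} with $z=0$ has $\|u_{t_2}-g_\mu\|^\mu\le\delta''$ for some bounded $\mu$. The argument follows~\cite{FM,Rothe}.

For $z'$ large in terms of $K'$, the functions $\min(u_1,g_{-z'})$ and $\max(u_1,g_{z'})$ are within $\delta_0$ of $g_{-z'}$ and $g_{z'}$ respectively, in the correspondingly translated norms. By Lemma~\ref{stab}(a) and comparison, $u$ is trapped between two solutions which converge exponentially fast in $\|\cdot\|$ to translates of $g$.

If the claim were false, then Lemma~\ref{stab}(a) and parabolic compactness would give an entire solution, trapped between two translates of $g$, which stays at positive distance from all translates of $g$. Along this solution the energy $\int e^{\alpha x}(\frac12u_x^2-\int_0^uf)\,dx$ is bounded, because $\alpha<2$, and its derivative is $-\int e^{\alpha x}(\partial_tu)^2dx$. So along a sequence of times the solution converges to a trapped stationary solution. This limit lies on the unstable manifold of the saddle $u=1$, and is therefore a translate of $g$, which is a contradiction.

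\emph{Step 3.} Apply Steps 1 and 2 starting from time $t-4\ell_1$. With probability at least $1-2\delta'$, at a step time a bounded time later, $p$ is within $2\delta''$ of a translate of $g$ in $\|\cdot\|$, and the recentred $A$ is bounded by a constant. As long as the steps are calm, Lemma~\ref{stab}(a) keeps $p$ close to this translate for the next $4\ell_1$ units of time. Thus~\eqref{Adrift} applies, and by~\eqref{Anoise} each step fails to be calm with probability at most $C\ep^{1-\mathsf s-\eta}$. So with high probability all these steps are calm. After time $\ell_1$, Lemma~\ref{stab}(a) gives $\|p_s-g_{\mu_s}\|^{\mu_s}\le C(h+\ep^\eta)$, and so $t$ is regular.
\end{proof}

\section{The linear part of a block}\label{s5}

Fix a block and an event $E$ as in Proposition~\ref{block}. Translate space so that $\mu_0=0$, and write $\E_E=\E[\,\cdot\,;E]$ and $\Pp_E=\Pp(\cdot\cap E)$. Put $b=L/4$ and $\lambda'=1-1/L$, and let
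\[
\rho=\begin{cases}\ell&\text{if }\sigma>\ell,\\ \sigma&\text{if }\sigma\le\ell\text{ and }\alpha<3/2,\\ \sigma+t_0\lfloor L/(20t_0)\rfloor&\text{if }\sigma\le\ell\text{ and }\alpha\ge3/2.\end{cases}
\]
By Lemma~\ref{stab}(a), $\|p_s-g\|\le\nn$ at all step times $s\in[-2\ell_1,\ell]$ with $s<\sigma$, and $\ell$ is regular if $\sigma>\ell$. In a storm, compare $p$ with the noiseless solution started from $p_{\sigma-t_0}$. Since $|f'|\le3$ on $[0,1]$, up to time $\rho$ they differ by at most $CL^2\sqrt\ep\,e^{3L/20}\le\ep^{1/3}$ in supremum norm. Thus there is a negligible $\nn_0\ge h$ such that
\begin{equation}\label{close}
\|p_s-g\|_\infty\le\nn_0\ \text{ for }s\in[-2\ell_1,\rho],\qquad |(p_\rho-g)\one_{x\le b}|_\lambda\le\nn_0 .
\end{equation}

We measure random variables by the norm
\[
\|\xi\|_*=\inf\big\{\sqrt\tau\,(\E_E\xi_1^2)^{1/2}+\tau\,\E_E|\xi_2|:\ \xi=\xi_1+\xi_2\big\}.
\]
For any event $B$, it satisfies
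\begin{equation}\label{star}
\E_E[\xi^2\wedge1]\le\frac{2(\|\xi\|_*^2+\|\xi\|_*)}\tau,\qquad \E_E[|\xi|;B]\le\|\xi\|_*\Big(\sqrt{\Pp_E(B)/\tau}+\frac1\tau\Big).
\end{equation}
We call $\xi$ \emph{small} if $\E_E[\xi^2\wedge1]=o(\ell/\tau)$. In particular, $\xi$ is small if $\|\xi\|_*\le CL^4$. For step times $t$ and $s$, let
\[
\chi_t=L\sqrt\ep+\sum_k|\zeta^k_t|_\psi,\qquad \cN_s=\sum_{-\ell_1\le t<s}\Big(\chi_t+\sum_k\int_0^{t_0}|\zeta^k_{t,v}|_\psi\,dv\Big),
\]
and let $X_s=\ip{p_s}{e^{\lambda'x}}$. When $\alpha\ge3/2$, put $x^*=\beta L$ and $r=\alpha\beta/2>1$.

\begin{lemma}\label{mom}
\begin{enumerate}\itemsep0pt
\item[(a)] $\E_E[X_s;s\le\rho]\le CL$ for $s\ge-\ell_1$.
\item[(b)] $\|\cN_{s\wedge\rho}\|_*\le CL(\ell_1+s)$ for step times $s\ge0$.
\item[(c)] $\Pp_E(\sigma\le\ell)\le\ep^{-7\eta}\ell/\tau$. If $\alpha<3/2$, then $\Pp_E(\sigma\le\ell)=o(\ell/\tau)$.
\item[(d)] If $\alpha\ge3/2$, then $\E_E[\ep^{r-1}A_\rho;\sigma\le\ell]\le\ep^{c_1}/\tau$, where $c_1=\frac12\min(r-1,c_0/20)$.
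\end{enumerate}
\end{lemma}
\begin{proof}
At negative times $s$ we replace $E$ by the larger event that the conditions for regularity hold up to time $s$. We also centre space at $\mu_{-2\ell_1}$, which is a negligible change.

(a) At time $-2\ell_1$ we have $|p|_\lambda\le C$. Each individual has mass $h/N$, so none lies beyond $CL$, and $X_{-2\ell_1}\le N^C$. By~\eqref{mp} and~\eqref{close}, the drift of $X$ is at most
\[
\big((\lambda'-1)(\lambda'-\alpha+1)+Ch^2\big)X+3\ip{p^2}{e^{\lambda'x}}\le-cX/L+C .
\]
Since $\ell_1/L\gg\log N$, this proves (a).

(b) By (a), $\E_E[\tilde p_t(x);t<\rho]\le C\min(1,Le^{-\lambda'x})$. Set $x^*=\infty$ if $\alpha<3/2$. Let $\omega$ be $\psi$ or $e^{\lambda x}$. We bound the part of $\ip{|\zeta^k_t|}\omega\one_{t<\rho}$ with $x\le x^*$ in $L^2$, and the rest in $L^1$. Lemma~\ref{noise}(a) and Minkowski's inequality give
\begin{equation}\label{split}
\big\|\ip{|\zeta^k_t|}\omega\one_{t<\rho}\big\|_*\le C\sqrt{\tau\ep}\int_{-\infty}^{x^*}\min(1,\sqrt Le^{-\lambda'x/2})\,\omega\,dx+C\tau L\int_{x^*}^\infty e^{-\lambda'x}\omega\,dx .
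\end{equation}
For $\omega=\psi$, this is at most $CL$ in each of the three cases of~\eqref{tau}. At intermediate times $v$ there is an extra factor $v^{-1/2}$, which is integrable. As $\tau\ep\le C$, (b) follows.

(c) For $\alpha\ge3/2$ and $\omega=e^{\lambda x}$, the right side of~\eqref{split} is at most $CL\ep^{-\eta\beta}$. Since $\beta\le2$, the claim follows from~\eqref{star}. For $\alpha<3/2$, we have $|\zeta_t\one_{x\le b}|_\lambda\le\ep^{1/4}$ by Lemma~\ref{noise}(b). The remaining part has second moment at most $C\ep Le^{-(\lambda'-2\lambda)b}$. Since $2(\alpha-1)^+<1$ and $\eta$ is small, Chebyshev's inequality gives the claim.

(d) For $x\ge0$ we have $\ep^{r-1}e^{\alpha x/2}\le C(\psi+e^{\lambda'x}/\tau)$. Hence $\ep^{r-1}A_\sigma\le C(1+\cN_\rho+X_\sigma/\tau)$. By (a)--(c) and~\eqref{star}, $\E_E[\ep^{r-1}A_\sigma;\sigma\le\ell]\le\ep^{-8\eta}/\tau$. By~\eqref{Adrift}, $\E[A_\rho|\cF_\sigma]\le C+C\ep^{c_0/20}A_\sigma$ in a storm. This proves (d).
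\end{proof}

In each calm step before $\sigma$ we also have the pathwise bound
\begin{equation}\label{calmchi}
\chi_t\le\nn .
\end{equation}
Indeed, for $x\le b$ we can use Lemma~\ref{noise}(b). For $x>b$ we use $|\zeta^k_t|\le p_{t+t_0}+u_{t_0}$ and $\psi\le e^{-\eta b}e^{\lambda x}$.

\begin{lemma}\label{mix}
If $0$ is regular, then $|q_0-Y_0p_0|_\psi+\sup_{|x|\le R}|q_0-Y_0p_0|\le C\sum_{-\ell_1\le t<0}\chi_t\le\nn$.
\end{lemma}
\begin{proof}
Let $\bar q_t$ and $\bar p_t$ be obtained from $q_{-\ell_1}$ and $p_{-\ell_1}$ by applying the operators $\cK_t$ in turn, without noise. By~\eqref{cons} and~\eqref{close}, each product of these operators has norm $1+O(\nn)$ for $|\cdot|_\psi$. So $q_0-\bar q_0$ and $p_0-\bar p_0$ are at most $C\sum\chi_t$, both in $|\cdot|_\psi$ and uniformly on $[-R,R]$. Moreover $\ip{\bar p_t}\psi=Z_0+O(\nn)$, and $|\bar p_t|_\lambda\le C$ by Lemma~\ref{stab}(b).

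Choose $y_t$ so that $z_t=\bar q_t-y_t\bar p_t$ satisfies $\ip{z_t}\psi=0$. Then $|\cK_tz_t|_\lambda\le\frac14|z_t|_\lambda$ and $|\ip{\cK_tz_t}\psi|\le\nn|z_t|_\lambda$. Hence $|z_{t+t_0}|_\lambda\le\frac12|z_t|_\lambda$, and $z_0$ is $O(e^{-c\ell_1})$ in both norms. This proves the bound with $y_0$ in place of $Y_0$. Evaluating at $x=0$ gives the same bound for $|y_0-Y_0|$.
\end{proof}

Let $w=q-Y_0p$. Propagating the noise forward with~\eqref{cons} as above, we find that for step times $s\in[0,\rho]$,
\begin{equation}\label{wbound}
|w_s|_\psi+\sup_{|x|\le R+1}|w_s|\le C\cN_s,\qquad \int_0^\rho|w_v|_\psi dv\le C\ell\cN_\rho,\qquad\int_0^\rho|p_v|_\psi dv\le C\ell(1+\cN_\rho).
\end{equation}
By~\eqref{calmchi}, $|w_s|_\psi\le\nn$ at step times $s\le\ell$ with $s<\sigma$. The noise added between $\sigma-t_0$ and $\rho$ contributes at most $\ep^{1/3}$ in supremum norm, so
\begin{equation}\label{wnear}
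|w_\rho\one_{x\le b}|_\psi\le\nn .
\end{equation}
The same propagation shows that for colours assigned at time $0$, and any $y\in[0,1]$,
\begin{equation}\label{recolour}
|Y^k_\ell-y|\le C|q^k_0-yp_0|_\psi+\nn\quad\text{on }\{\sigma>\ell\}.
\end{equation}

Let $\rho'$ be the minimum of $\rho$ and the time at which $\int_0^s|p_v|_\psi dv$ reaches $\nn_0^{-1/2}$. By~\eqref{wbound} and~\eqref{star}, $\Pp_E(\rho'<\rho)=o(\ell/\tau)$. The reproductive value gained by colour $k$ is
\[
\cW^k=M^k_{\rho'}(\psi)-M^k_0(\psi),
\]
and we take $M^k_0=0$ from now on. By~\eqref{mp} and~\eqref{adj}, the drift of $\ip z\psi$ is $O(\nn_0|z|_\psi)$ for $z=q^k$ and for $z=w^k$. Hence
\begin{align}
M^k_s(\psi)&=\ip{q^k_s-q^k_0}\psi+O(\nn)&&\text{for }s\le\rho',\label{Mq}\\
\ip{w_\rho}\psi&=\cW-Y_0\textstyle\sum_k\cW^k+O(\cN_0+\nn\cN_\rho)&&\text{on }\{\rho'=\rho\}.\label{Mw}
\end{align}
The error in~\eqref{Mw} is small. For $\alpha\ge3/2$, let $\psi_*(x)=e^{(\alpha-1)x}$, so that $\psi=\psi_*(1-g)$. Define $W^k=\ip{q^k_\rho\one_{x>b}}{\psi_*}$ and $W=\sum_kW^k$. By~\eqref{close}, \eqref{wnear} and~\eqref{Mq},
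\begin{equation}\label{WW}
\cW^k=W^k+O(\nn)\quad\text{on }\{\rho'=\rho\}.
\end{equation}

\section{The law of the reproductive value}\label{s6}

With $|v|=\sum_k|v^k|$, define
\[
\Phi(y,v)=\Big(v-y\sum_kv^k\Big)\frac{J(|v|/(\theta Z_0))}{|v|},\qquad \Phi(y,0)=0 .
\]
For $\alpha<3/2$ we take $\theta=1$ in this formula. The function $\Phi$ is bounded and continuous, and $\Phi(y,v)=(v-y\sum_kv^k)/Z_0+O(|v|^2)$.

\begin{prop}\label{law}
For each fixed $u>0$:
\begin{enumerate}\itemsep0pt
\item[(a)] $\E_E\,\cR_F(Y_0,Y_0+\Phi(Y_0,\cW))=(\E_E\,GF(Y_0)+o(1))\,\ell/\tau$;
\item[(b)] $\E_E[|\cW|^2\wedge1]\le C\ell/\tau$, and $\Pp_E(|\cW|>u)\le(Cu^{-1}\one_{\alpha>3/2}+Cu^{-2}\one_{\alpha>3/2}+o(1))\,\ell/\tau$;
\item[(c)] $\Pp_E(|\cW^k|>u,\ |\cW^l|>u)=o(\ell/\tau)$ for $k\ne l$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof for $\alpha<3/2$]
Split $\psi$ at $x=C\log L$, with $C$ large. By~\eqref{qv} and Lemma~\ref{mom}(a), the right part contributes a variance $o(\ep\ell)$ to $\cW$. The left part has quadratic variation at most $\ep L^{C''}$ for some $C''$, so its fourth moment is $o(\ep)$ by the Burkholder--Davis--Gundy inequality. Thus $\E_E[|\cW|^2\wedge|\cW|^3]=o(\ep\ell)$.

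On the left part, \eqref{close}, \eqref{wbound} and Lemma~\ref{mom} allow us to replace $q^k$ by $Y^k_0g$ in~\eqref{qv}, and $\rho'$ by $\ell$. The errors are $o(\ep\ell)$ in mean. So the conditional covariance of $\cW^k$ and $\cW^l$ is, up to such an error,
\[
\ep\ell\int\big(\delta_{kl}Y^k_0g-Y^k_0Y^l_0g^2\big)\psi^2\,dx .
\]
The corresponding covariance of $(\cW-Y_0\sum_k\cW^k)/Z_0$ is $\ep\ell Z_0^{-2}Y^k_0(\delta_{kl}-Y^l_0)\int g\psi^2$. Since $\int g\psi^2=\mathrm B(2\alpha,3-2\alpha)$, this equals $Y^k_0(\delta_{kl}-Y^l_0)\ell/\tau$. Taylor's formula gives (a), and the moment bounds give (b) and (c).
\end{proof}

\begin{proof}[Proof for $\alpha\ge3/2$]
Let $c_*=\Gamma(-\beta)(\theta Z_0)^\beta$ if $\alpha>3/2$, and $c_*=Z_0^2/2$ if $\alpha=3/2$. We show that for $\vartheta$ with positive entries,
\begin{equation}\label{laplace}
\frac\tau\ell\,\E_E\big[e^{-\vartheta\cdot\cW}-1\big]=c_*\,\E_E\Big[\sum_kY^k_0\vartheta_k^\beta\Big]+o(1).
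\end{equation}

The function $\mathcal U=\psi_*-\mathcal V$ solves $\mathcal U''-\alpha\mathcal U'+(\alpha-1)\mathcal U=-\frac12\mathcal V^2$. It is $o(\psi_*)$ at $-\infty$ and $O(\psi_*)$ at $+\infty$. Therefore
\[
\mathcal U(x)=\frac1{2(2-\alpha)}\int\min\big(e^{x-y},e^{(\alpha-1)(x-y)}\big)\mathcal V(y)^2dy .
\]
As $x\to-\infty$, we get $\mathcal U(x)\sim Ie^x/(2(2-\alpha))$ if $\alpha>3/2$, and $\mathcal U(x)\sim|x|e^x$ if $\alpha=3/2$. Set
\[
V_k(x)=\ep^{-1}\mathcal V(x-x^*+\beta\log\vartheta_k),\qquad U_k=\vartheta_k\psi_*-V_k .
\]
Then $U_k''-\alpha U_k'+\gamma(0)U_k=-\frac\ep2V_k^2$, and
\begin{equation}\label{Ubound}
\ep V_k^2\le CU_k\le C\min\big(e^{\lambda'x}/\tau,\ \ep^{r-1}e^{\alpha x/2}\big),\qquad \tau U_k(x)\to\frac{c_*\vartheta_k^\beta}{2-\alpha}\,e^x,
\end{equation}
the convergence being locally uniform. Also $0\le V_k\le\min(C/\ep,\vartheta_k\psi_*)$. The first two derivatives of $V_k$ are $O(V_k)$, and the first four derivatives of $U_k$ are $O(U_k)$.

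Let $\varphi_k=\vartheta_k\psi-U_k=V_k-\vartheta_k\psi_*g$, and define
\[
H_s=\sum_k\big(\vartheta_kM^k_s(\psi)-\ip{q^k_s}{U_k}+\ip{q^k_0}{U_k}\big).
\]
By~\eqref{Mq}, $H_s=\sum_k\ip{q^k_s-q^k_0}{\varphi_k}+O(\nn)$ for $s\le\rho'$. Since $\psi_*g$ is integrable, $H_s\ge-C$ for $s\le\rho'$. Similarly $\cW^k\ge-C$. By~\eqref{mp},
\[
dH=\sum_kdM^k(\varphi_k)+\sum_k\ip{q^k}{\tfrac\ep2V_k^2-(\gamma(p)-\gamma(0))U_k+O(h^2U_k)}\,ds .
\]
The jumps of $H$ are $O(h^2)$. By~\eqref{qv}, \eqref{close} and~\eqref{Ubound}, its quadratic variation grows at rate
\[
\ep\sum_k\ip{q^k}{V_k^2}+O\big(\nn X/\tau+\ep\ip p{g\psi_*^2}\big).
\]
The terms in $V_k^2$ cancel when we apply It\^o's formula to $e^{-H}$, which leaves
\begin{equation}\label{ito}
\E_E[e^{-H_{\rho'}}-1]=\E_E\int_0^{\rho'}e^{-H_s}\Big(\sum_k\ip{q^k_s}{(\gamma(p_s)-\gamma(0))U_k}+O\big(\nn X_s/\tau+\ep\ip{p_s}{g\psi_*^2}\big)\Big)ds .
\end{equation}
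Splitting at $x=C\log L$, and using~\eqref{close} and Lemma~\ref{mom}(a), we see that $\ip{p_s}{g\psi_*^2}\one_{s\le\rho}$ has bounded mean. Since $\ep=o(1/\tau)$, the error terms contribute $o(\ell/\tau)$.

Now $|\gamma(p)-\gamma(0)|\le C(g+\nn_0)$. So the main term is at most $C(1+\nn X_s)/\tau$, and the region $|x|>R$ contributes at most $(o_{R\to\infty}(1)+\nn X_s)/\tau$ to it. By~\eqref{wbound}, \eqref{Mq} and Lemma~\ref{mom}, under $\Pp_E$ we have $H_s\to0$ and $|q^k_s-Y^k_0g|_\psi\to0$ in probability, uniformly in $s\le\ell$. Also $\Pp_E(\rho'\ne\ell)\to0$. Finally,
\[
\int g\,(\gamma(g)-\gamma(0))\,e^x\,dx=\int\big((3-\alpha)g^2-2g^3\big)e^x\,dx=2-\alpha .
\]
By~\eqref{Ubound}, the right side of~\eqref{ito} is therefore $\ell/\tau$ times the right side of~\eqref{laplace}.

It remains to replace $H_{\rho'}$ by $\vartheta\cdot\cW$. Both are bounded below, and $\Pp_E(\rho'<\rho)=o(\ell/\tau)$. On $\{\rho'=\rho\}$ they differ by at most $\sum_k\ip{p_0+p_\rho}{U_k}$. By~\eqref{Ubound} and Lemma~\ref{mom}(a),(d), this has mean $O(L/\tau)=o(\ell/\tau)$. This proves~\eqref{laplace}.

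As $E$ is arbitrary, \eqref{laplace} remains true with a factor $B(Y_0)$ on both sides, where $B$ is any monomial. Pass to a subsequence along which the numbers $\bar y_k=\E_E[B(Y_0)Y^k_0]$ converge. Consider the compound Poisson law with L\'evy measure
\[
\Upsilon_n=\frac\tau\ell\,\E_E[B(Y_0);\cW\in\cdot\,].
\]
By~\eqref{laplace}, its Laplace transform converges to $\exp(c_*\sum_k\bar y_k\vartheta_k^\beta)$, so it converges weakly. If $\alpha=3/2$, the limit is Gaussian with covariance $Z_0^2\bar y_k\delta_{kl}$. If $\alpha>3/2$, the limit has no Gaussian part, and its L\'evy measure is $\bar y_k(\theta Z_0)^\beta v^{-1-\beta}dv$ on the $k$th positive half-axis.

Weak convergence of infinitely divisible laws implies convergence of the L\'evy measures away from $0$ and of the truncated covariances \cite[Theorem~15.14]{Kal}. This gives (b) and (c). It also identifies the limit of $\int\Psi\,d\Upsilon_n$ for each bounded continuous $\Psi$ that equals a quadratic form plus $O(|v|^3)$ near $0$. The function $\cR_F(y,y+\Phi(y,v))$ is a polynomial in $y$ whose coefficients are such functions of $v$. Since $\Phi(y,\theta Z_0we_k)=J(w)(e_k-y)$, we obtain (a).
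\end{proof}

\section{The response of the front to a storm}\label{s7}

In the first part of this section $\alpha\ge3/2$, and constants may depend on $K$. We index the step times from $\rho$ onwards by $i=0,1,\dots$, and write $\cK_{j\to i}=\cK_{i-1}\cdots\cK_j$. For $\nu\in\R$, let
\[
\psi^\nu=\psi_*(1-g_\nu)=e^{(\alpha-1)\nu}\psi(\cdot-\nu),\qquad \phi^\nu=\psi_*(1-g_\nu)^2=e^{(\alpha-1)\nu}\phi(\cdot-\nu).
\]
The following lemma is deterministic.

\begin{lemma}\label{storm}
Suppose that~\eqref{close} holds, that $W\le K$, and that $|p_\rho|_\lambda\le e^{L^2}$. Suppose also that $\|\zeta_i\|\le\nn$ for $i<i_1$, where $i_1t_0\le2\ell$. Then there are $\nu_i$ and $\omega_i$, for $i\le i_1$, with
\[
\nu_0=0,\qquad |\nu_{i+1}-\nu_i|\le C\omega_i,\qquad\max_i\omega_i=o(1),\qquad\sum_i\omega_i\le CW+\nn,
\]
such that the following hold.
\begin{enumerate}\itemsep0pt
\item[(a)] In step $i$ we have $\|u_s-g_{\nu_i}\|_\infty\le C\omega_i$ and $|p_i|_\lambda\le Ce^{L^2}$. If $it_0\ge\ell_1$, then $\|p_i-g_{\nu_i}\|\le\nn$.
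\item[(b)] For every $z$, we have $|\cK_{j\to i}z|_\psi\le C|z|_\psi$ and $\ip{\cK_{0\to i}z}{\psi^{\nu_i}}=\ip z\psi+O((W+\nn)|z|_\psi)$.
\item[(c)] If $it_0\ge\ell_1$, then $\ip{\cK_{0\to i}g}{\psi^{\nu_i}}/\ip{p_i}{\psi^{\nu_i}}=1-J(W/(\theta Z_0))+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The family ahead of the front.} Let $v_0=p_\rho\one_{x>b}$. In step $i$, put $\bar v_s=e^{(\alpha-1)s}P_sv_i$, and then $v_{i+1}=\one_{x\ge0}\bar v_{t_0}$. Define
\[
W_i=\ip{v_i}{\psi_*},\qquad\xi_i=\|v_i\|_\infty+\ip{v_i}{e^{\lambda x/2}} .
\]
Up to a factor $1+O(\nn)$, the function $\psi_*v_i$ is $W$ times the density of a random walk. This walk starts to the right of $b$, has drift $-(2-\alpha)+o(1)$ and variance $2+o(1)$ per unit time, and is killed if it is negative at a step time. It spends a bounded expected number of steps in any unit interval. Its density at step $i$ is at most $Ci^{-1/2}$, and with high probability it stays beyond $b/2$ for $\sqrt L$ steps. We have $\lambda/2<\alpha-1$, $\|v_0\|_\infty\le\nn$ and $\|v_{i+1}\|_\infty\le C\ip{v_i}{e^{\lambda x/2}}$. It follows that
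\begin{equation}\label{xi}
\sum_i\xi_i\le CW+\nn,\qquad\max_i\xi_i=o(1).
\end{equation}
Since $\lambda\in(\alpha-1,1)$, we have $|v_i|_\lambda\le e^{L^2-ci}$. The kernel bound gives
\begin{equation}\label{vsq}
\|\bar v_s\|_\infty\le C\xi_i,\qquad\ip{\bar v_s^2}{e^{\lambda x}+\psi_*}\le Cs^{-1/2}\xi_i^2 .
\end{equation}

\emph{The rest of the population.} We construct $\nu_i$ inductively, for as long as $|\nu_i|\le C_K$, where $C_K$ is a large constant. Let $d_i=\|p_i-v_i-g_{\nu_i}\|^{\nu_i}$, so that $d_0\le\nn$. In step $i$, let $u'$ be the noiseless solution started from $p_i-v_i$. Then $u-u'-\bar v$ solves a linear equation with bounded potential, zero initial data and forcing $O(\bar v(|u'|+\bar v))$. By~\eqref{vsq}, its norm is at most $C\xi_i$. The same bound holds for $\|\bar v_{t_0}\one_{x<0}\|$. Lemma~\ref{stab}(a), applied to $u'$, gives $\nu_{i+1}$ such that
\[
d_{i+1}\le\tfrac12d_i+C\xi_i+\nn,\qquad|\nu_{i+1}-\nu_i|\le Cd_i .
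\]
Put $\omega_i=d_i+\xi_i+\nn$. By~\eqref{xi}, the stated properties of $\omega_i$ hold, and so does (a). In particular, $\sum_i\omega_i^2=o(1)$.

\emph{The position of the front.} Let $a_i=e^{(\alpha-1)\nu_i}$, and consider $\mathcal P(u,\nu)=\ip{u-g_\nu}{\phi^\nu}$. By~\eqref{adj} and~\eqref{vsq}, during step $i$ the quantity $\mathcal P(u_s,\nu_i)$ changes by at most
\[
C\int_0^{t_0}\ip{(u_s-g_{\nu_i})^2}{\psi_*}ds+\nn\le C\omega_i^2+\nn .
\]
Adding $\zeta_i$ changes it by $O(\nn)$. The function $|\partial_\nu\phi^\nu|\le2\psi_*g_\nu$ is integrable, so replacing $\nu_i$ by $\nu_{i+1}$ changes it by
\[
-Z_1a_i(\nu_{i+1}-\nu_i)+O(\omega_i^2+\nn)=-\beta Z_1(a_{i+1}-a_i)+O(\omega_i^2+\nn).
\]
Moreover $\mathcal P(p_i,\nu_i)=W_i+O(\omega_i)$. Summing over the steps, and using $\beta Z_1=\theta Z_0$, we obtain
\begin{equation}\label{phase}
W-W_i=\theta Z_0(a_i-1)+o(1),\quad\text{uniformly in }i .
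\end{equation}
Since $0\le W_i\le W+o(1)$, the bound $|\nu_i|\le C_K$ is never attained, and the construction continues up to $i_1$.

\emph{Tracers.} Let $\mathcal J_i=\cK_i^*\psi^{\nu_{i+1}}-\psi^{\nu_i}$. By (a) and~\eqref{cons}, $|\mathcal J_i|\le C\omega_i\psi$. Applying this to $|z|$ and then to $z$ proves (b).

For (c), let $z_i=\cK_{0\to i}g$ and $m_i=\ip{z_i}{\psi^{\nu_i}}/(Z_0a_i)$. We write $\Delta m_i=m_{i+1}-m_i$, and similarly for other sequences. Then $|\Delta m_i|\le C\omega_i$. By (a), $|\cK_ig_{\nu_i}-g_{\nu_{i+1}}|_\lambda\le C\omega_i$. So by Lemma~\ref{stab}(b), the numbers $e_i=|z_i-m_ig_{\nu_i}|^{\nu_i}_\lambda$ satisfy $e_{i+1}\le\frac12e_i+C\omega_i$. Hence $\max_ie_i=o(1)$, and
\[
Z_0\,\Delta(m_ia_i)=\ip{z_i}{\mathcal J_i}=m_i\ip{g_{\nu_i}}{\mathcal J_i}+o(\omega_i).
\]
By Duhamel's formula, \eqref{adj} and~\eqref{vsq},
\[
|\ip{v_i}{\mathcal J_i}|\le C\int_0^{t_0}\ip{\bar v_s\,|u_s-g_{\nu_i}|}{\psi_*}ds+C\omega_i\ip{\bar v_{t_0}}{\psi_*g}+\nn\le C\omega_i^2+\nn .
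\]
Therefore $\Delta\ip{p_i}{\psi^{\nu_i}}=\ip{g_{\nu_i}}{\mathcal J_i}+O(\omega_i^2+\nn)$. Combining the two identities gives
\[
Z_0(m_ia_i-1)=\sum_{j<i}m_j\,\Delta\ip{p_j}{\psi^{\nu_j}}+o(1).
\]
By~\eqref{phase}, uniformly in $j$,
\[
\ip{p_j}{\psi^{\nu_j}}=Z_0a_j+W_j+o(1)=Z_0(1-\theta)a_j+\theta Z_0+W+o(1).
\]
The sequence $m_j$ has bounded variation, so summation by parts gives $\sum_{j<i}(a_j\Delta m_j+\theta m_j\Delta a_j)=o(1)$, uniformly in $i$. A second summation by parts, against $a_j^{\theta-1}$, gives $m_ia_i^\theta=1+o(1)$. When $it_0\ge\ell_1$, we have $W_i\le\nn$, so $\ip{p_i}{\psi^{\nu_i}}=Z_0a_i+O(\nn)$ and $a_i=1+W/(\theta Z_0)+o(1)$. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
We return to general $\alpha\in(0,2)$. When $\alpha\ge3/2$, let $c_2=c_1/16$, and recall that $\eta$ is small, so that $\eta\le c_2/10$. Let $\cS$ be the event that the bound on $\zeta$ in Lemma~\ref{noise}(b) holds throughout the block, and that either $\sigma>\ell$ or all of the following hold:
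\begin{itemize}\itemsep0pt
\item $\alpha\ge3/2$ and $W\le K$;
\item $|p_s|_\lambda\le e^{L^2}$ at all step times $s\in[0,\rho]$;
\item $|\zeta_t|_\lambda\le\ep^{c_2}$ for all steps in $[\rho,2\ell]$.
\end{itemize}
By~\eqref{close} and Lemmas~\ref{storm}(a) and~\ref{stab}(a), on $\cS$ the front is steady and $\ell^+$ is regular.

(i) The first claim, and the case $\alpha<3/2$, follow from Lemma~\ref{mom}(c). Let $\alpha\ge3/2$. By~\eqref{WW} and Proposition~\ref{law}(b), $\Pp_E(W>K)\le(C/K+o(1))\ell/\tau$, where $C$ does not depend on $K$. By Lemma~\ref{mom}(a),(d), outside an event of probability $o(\ell/\tau)$ the second condition holds in a storm, and so does $\ep^{r-1}A_\rho\le\ep^{c_1/2}$.

Suppose that these hold and that $W\le K$. Up to the end of the first step that violates the third condition, Lemma~\ref{storm}(a) shows that~\eqref{Adrift} applies. So the conditional mean of $A$ stays below $C+A_\rho$. Here $\mathsf s\ge1/2$ and $1-r\mathsf s\ge-4\eta$, so~\eqref{Anoise} bounds the conditional mean of each $|\zeta^k_t|_\lambda$ by $C\ep^{c_1/4-4\eta}$. By Markov's inequality, with conditional probability at least $1-\ep^{c_2}$ we have
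\begin{equation}\label{quiet}
\sum_k|\zeta^k_t|_\lambda\le\ep^{c_2}\quad\text{for all steps in }[\rho,2\ell].
\end{equation}
Since $\ep^{c_2}\Pp_E(\sigma\le\ell)=o(\ell/\tau)$, this proves (i).

In the rest of the proof we work on $\cS$. We discard the events $\{\rho'<\rho\}$ and, in a storm, the failure of~\eqref{quiet}. Their probability is $o(\ell/\tau)$, and the variables to be estimated are bounded. Note that $\ell\ep^{c_2}\one_{\sigma\le\ell}$ is small, by Lemma~\ref{mom}(c).

(iii) By~\eqref{wbound}, \eqref{cons}, Lemma~\ref{storm}(b) and~\eqref{quiet}, we have $D\le C\cN_{\ell_1\wedge\rho}+C\ell\ep^{c_2}\one_{\sigma\le\ell}$. This is small by Lemma~\ref{mom}(b).

(ii) Let $\mathcal E=Y_{\ell^+}-Y_0-\Phi(Y_0,\cW)$. By~\eqref{lip}, the Cauchy--Schwarz inequality, Proposition~\ref{law}(a),(b) and part (i), it suffices to show that $\mathcal E\one_\cS$ is small.

Suppose that $\sigma>\ell$. Lemma~\ref{mix}, applied at time $\ell$, shows that $Y_\ell-Y_0$ differs from $\ip{w_\ell}\psi/\ip{p_\ell}\psi$ by at most $C\sum_{\ell-\ell_1\le t<\ell}\chi_t$, which is small by~\eqref{split}. Also $\ip{p_\ell}\psi=Z_0+O(\nn)$. So~\eqref{wbound} and~\eqref{Mw} give
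\begin{equation}\label{err}
|\mathcal E|\le C|\cW|^2+\text{a small variable}.
\end{equation}

In a storm, let $\cK$ be the product of the step operators over $[\rho,2\ell]$, and let $\nu$ be the last of the $\nu_i$. By~\eqref{quiet}, Lemma~\ref{storm}(b), and Lemma~\ref{mix} at time $2\ell$,
\begin{equation}\label{final}
Y_{2\ell}=\frac{\ip{\cK q_\rho}{\psi^\nu}}{\ip{p_{2\ell}}{\psi^\nu}}+O(\ell\ep^{c_2}),\qquad
Y_{2\ell}-Y_0=\frac{\ip{\cK w_\rho}{\psi^\nu}}{\ip{p_{2\ell}}{\psi^\nu}}+O(\ell\ep^{c_2}).
\end{equation}
The denominator is bounded below and equals $Z_0+O(W+\nn)$. By Lemma~\ref{storm}(b), the second ratio is therefore $\ip{w_\rho}\psi/Z_0+O((W+\nn)|w_\rho|_\psi)$. By~\eqref{wbound}, \eqref{wnear} and~\eqref{WW},
\[
W\le|\cW|+\nn,\qquad|w_\rho|_\psi\le C\min(\cN_\rho,|\cW|+\nn).
\]
So this error is at most $C|\cW|^2+\nn\cN_\rho$, and~\eqref{err} holds in a storm too. By Proposition~\ref{law}(b), for each $u\in(0,1)$,
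\begin{equation}\label{smallu}
\E_E[|\mathcal E|^2;\ \cS,\ |\cW|\le u]\le(Cu^2+o(1))\,\ell/\tau .
\end{equation}

It remains to consider $\{|\cW|>u\}$. If $\alpha\le3/2$, this event has probability $o(\ell/\tau)$. If $\alpha>3/2$, it has probability at most $C_u\ell/\tau$, and by~\eqref{WW} it requires a storm. Fix $u'>0$. By Proposition~\ref{law}(c), we may assume that there is a colour $k$ with $W^l\le u'$ for all $l\ne k$. For such $l$, \eqref{close} and~\eqref{wnear} give $|q^l_\rho-Y^l_0g|_\psi\le u'+\nn$. By~\eqref{final} and Lemma~\ref{storm}(b),(c),
\[
Y^l_{2\ell}=Y^l_0\big(1-J(W/(\theta Z_0))\big)+O(u')+o(1)=Y^l_0+\Phi^l(Y_0,\cW)+O(u')+o(1).
\]
The coordinates of $\mathcal E$ sum to zero, so $|\mathcal E|\le Cu'+o(1)$. Let $n\to\infty$, then $u'\to0$, and finally $u\to0$ in~\eqref{smallu}. This shows that $\mathcal E\one_\cS$ is small, and completes the proof.
\end{proof}

\end{document}
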